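\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\db}{\bar\partial}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\title{On Higgs bundles of Gothen type in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a family of cyclic $Sp(2m,\mathbb{R})$-Higgs bundles which, for $m=2$, describes the Gothen components. For every $m\geq 2$, we show that the holonomy of each stable member is $j$-Anosov for all even $j$, and that its minimal surface is embedded. For odd $m$, these representations take every nonzero Toledo invariant. As an application, the minimal surface of a cyclic Higgs bundle in the $SL(n,\mathbb{R})$-Hitchin component is embedded for every $n\geq 3$. The proofs use the maximum principle for cooperative systems, first to bound the number of zeros of flat sections and then to estimate the minors of the parallel transport.
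\end{abstract}

\maketitle

\section{Introduction}
Let $\Sigma$ be a closed Riemann surface of genus $g\geq 2$, with canonical bundle $K$ and fundamental group $\Gamma$. By Hitchin \cite{Hitchin87} and Simpson \cite{Simpson88}, a stable Higgs bundle $(E,\phi)$ of degree zero over $\Sigma$ carries a harmonic metric. The metric produces an irreducible representation $\rho$ of $\Gamma$ and a $\rho$-equivariant harmonic map $f$ from $\widetilde\Sigma$ to a symmetric space. Since this passes through a nonlinear equation, two basic problems are hard to decide from $(E,\phi)$. Is $\rho$ discrete and faithful, or even Anosov? Is $f$ an embedding? The first is Question 1.1 of Bronstein--Davalo--Li \cite{BDL}.

In this paper, we settle both problems for the following Higgs bundles of rank $2m$, $m\geq2$. Fix $K^{\frac12}$ and a line bundle $N$, and put $L_j=NK^{\frac{m+1}{2}-j}$. Let
\[
E=L_1\oplus\cdots\oplus L_m\oplus L_m^{-1}\oplus\cdots\oplus L_1^{-1},
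\]
and let $\phi$ be given by the cycle of $K$-twisted arrows
\begin{equation}\label{bundle}
L_1\xrightarrow{1}\cdots\xrightarrow{1}L_m\xrightarrow{\mu}L_m^{-1}\xrightarrow{1}\cdots\xrightarrow{1}L_1^{-1}\xrightarrow{\nu}L_1,
\end{equation}
where $\mu\in H^0(N^{-2}K^m)$ and $\nu\in H^0(N^2K^m)$. We say that $(E,\phi)$ is \emph{of Gothen type}. Its holonomy lies in $Sp(2m,\R)$, and $f$ is a minimal immersion. It is stable, for example, when $0<\deg N\leq m(g-1)$ and $\mu\neq0$, with $\nu$ arbitrary. For $m=2$, these are the cyclic Higgs bundles in the components found by Gothen \cite{Gothen}. For $N=K^{\frac m2}$ and $\mu=1$, they are the cyclic Higgs bundles in the Hitchin component \cite{Hitchin92,Baraglia}.

Earlier results on the Anosov property come from two sources. The first is positivity, which covers Hitchin, maximal and $\Theta$-positive representations \cite{Labourie,BILW,GLW}. The second is a direct analysis of the Hitchin equation. Filip \cite{Filip} and Zhang \cite{Zhang} carried it out for $SO(2,3)$, and Bronstein--Davalo \cite{BD} for $SL(3,\R)$. Recently, Bronstein--Davalo--Li \cite{BDL} proved the Anosov property and embeddedness for the restricted minimal Slodowy slices outside type $E_8$. They also treated two families built on cycles of length four and five, and they describe parallel work of Davalo--Evans on $G_2'$. Li--Zhang \cite{LZ} obtained quasi-isometric embeddings from $4$-cyclic bundles. In all these direct results the cycle is short. The cycle (\ref{bundle}) is arbitrarily long, and no smallness is assumed on $\mu$ or $\nu$.

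\subsection{The Anosov property}
\begin{thm}\label{IntroAnosov}
Let $(E,\phi)$ be a stable Higgs bundle of Gothen type of rank $2m$. Then its holonomy is $j$-Anosov for $j=2,4,\cdots,2m-2$. In particular, it is discrete, faithful and a quasi-isometric embedding.
\end{thm}

\begin{rem}
The restriction to even $j$ is needed. If $g-1$ does not divide $\deg N$, then $\rho$ is not $j$-Anosov for any odd $j$, see Proposition \ref{odd}.
\end{rem}

For even $m$ these representations are maximal, so the single index $j=m$ follows from \cite{BILW}. For odd $m$ the Toledo invariant is $\deg N$, and we get the following.

\begin{cor}\label{IntroToledo}
Let $m\geq3$ be odd. Every integer $d$ with $0<|d|\leq m(g-1)$ is the Toledo invariant of an irreducible representation $\Gamma\to Sp(2m,\R)$ which is $j$-Anosov for all even $j$.
\end{cor}

\subsection{Embeddedness of the minimal surfaces}
\begin{thm}\label{IntroEmbed}
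Let $(E,\phi)$ be a stable Higgs bundle of Gothen type. Then $f:\widetilde\Sigma\to Sp(2m,\R)/U(m)$ is a proper embedding.
\end{thm}

A doubling argument gives the Hitchin case in odd rank as well.

\begin{thm}\label{IntroHitchin}
Let $n\geq3$ and $q_n\in H^0(K^n)$. The minimal immersion $\widetilde\Sigma\to SL(n,\R)/SO(n)$ associated to the point $(0,\cdots,0,q_n)$ of the Hitchin section is a proper embedding. Hence $\Sigma$ embeds as a minimal surface in the locally symmetric quotient.
\end{thm}

\begin{rem}
For $n=3,4$ these surfaces are well understood through affine spheres and maximal surfaces, see \cite{CTT,BDL}. To our knowledge Theorem \ref{IntroHitchin} is new for every $n\geq5$. We do not treat the non-cyclic points of the Hitchin section.
\end{rem}

\subsection{Zeros of flat sections}
A real flat section $v$ over $\widetilde\Sigma$ has components $v_j$ in $L_j$. The two extreme ones, $v_1$ and $v_m$, have isolated zeros with well-defined positive multiplicities. All the results above rest on the following bound.

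\begin{thm}\label{IntroZeros}
Let $(E,\phi)$ be a stable Higgs bundle of Gothen type and $v\neq 0$ a real flat section. Then $v_1$ and $v_m$ together have at most $m-1$ zeros on $\widetilde\Sigma$, counted with multiplicity.
\end{thm}

For $\mu=\nu=0$, the flat sections are the complex polynomials of degree at most $m-1$, and the zeros of $v_m$ and $v_1$ correspond to the roots inside and outside the unit disk. The theorem says that the bound survives for all $\mu,\nu$. The sections with many zeros in a half-plane then form the nested cones which prove Theorem \ref{IntroAnosov}.

\subsection{Maximum principle}
Dai and Li \cite{DaiLi} observed that the Hitchin equation of a cyclic Higgs bundle leads to cooperative systems with nonpositive column sums. They proved a maximum principle for such systems by comparing the minima of several functions, attained at different points. We use their idea twice. First, it lets us approximate the harmonic metric on large disks by solutions which look like the case $\mu=\nu=0$ near the boundary. For those, $v_1$ and $v_m$ glue to a pseudoholomorphic section of $\mathcal O(m-1)$ on a sphere. Second, we apply it on $\widetilde\Sigma\times\widetilde\Sigma$ to the principal minors of the parallel transport, whose logarithms turn out to have a concave sequence of infima.

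Several other ingredients have precedents. Components of flat sections were used to study monodromy by Filip \cite{Filip}. Toda systems on open surfaces were solved by exhaustion by Li--Mochizuki \cite{LM}. Counting zeros for real-linear Cauchy--Riemann operators is the basis of automatic transversality \cite{HLS}. Two-point maximum principles are surveyed in \cite{Brendle} and applied to maximal surfaces in \cite{CTT}. The passage from nested cones to a singular value gap is a variant of the criteria in \cite{FO,BG}.

\subsection*{Structure of the article} Section \ref{pre} sets up the equations. In Section \ref{MaxP}, we state the maximum principle and construct the approximating solutions. In Section \ref{zeros}, we count zeros. Section \ref{embed} is devoted to embeddedness and Section \ref{anosov} to the Anosov property.

\section{Preliminaries}\label{pre}
We identify $\widetilde\Sigma$ with the unit disk $\DD$ and write $\partial=\partial_z$, $\db=\partial_{\bar z}$, $\triangle=\partial\db$. Let $g_0=2(1-|z|^2)^{-2}$, so that $\triangle\log g_0=g_0$. The distance $\dist$ always refers to the metric $2g_0|dz|^2$ of curvature $-1$.

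\subsection{The Hitchin equation}
Choose holomorphic frames of the $L_j$ over $\DD$ in which the arrows marked $1$ in (\ref{bundle}) equal $dz$. If $(E,\phi)$ is stable, then $(\mu,\nu)\neq(0,0)$, and by \cite[Section 2]{DaiLi} the harmonic metric has the form
\begin{equation}\label{metric}
h=\mathrm{diag}(e^{u_1},\cdots,e^{u_m},e^{-u_m},\cdots,e^{-u_1}).
\end{equation}
\emph{Until the end of Section \ref{embed}, we only assume that $(\mu,\nu)\neq(0,0)$ and that $h$ is a harmonic metric on $\Sigma$ of the form (\ref{metric}).} Put
\[
a_0=\nu e^{u_1},\qquad a_j=e^{(u_{j+1}-u_j)/2}\quad(1\leq j\leq m-1),\qquad a_m=\bar\mu e^{-u_m},\qquad A_j=|a_j|^2.
\]
The Hitchin equation is
\begin{equation}\label{toda}
\triangle u_j=A_{j-1}-A_j,\qquad 1\leq j\leq m.
\end{equation}
The functions $A_j/g_0$ descend to $\Sigma$. So they are bounded, and for $1\leq j\leq m-1$ they are also bounded away from zero.

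\subsection{Flat sections}
In the unitary frames given by $h$, a real section of $E$ has coordinates $(v_1,\cdots,v_m,\bar v_m,\cdots,\bar v_1)$. It is flat for $\nabla^h+\phi+\phi^{*_h}$ if and only if
\begin{equation}\label{flat}
\partial v_j+\tfrac12(\partial u_j)v_j+a_{j-1}v_{j-1}=0,\qquad
\db v_j-\tfrac12(\db u_j)v_j+a_jv_{j+1}=0
\end{equation}
for $1\leq j\leq m$, where $v_0=\bar v_1$ and $v_{m+1}=\bar v_m$. A change of coordinate or of holomorphic frames multiplies each $v_j$ by a function of modulus one.

Let $V$ be the space of solutions of (\ref{flat}). Evaluation at any point is a real-linear isomorphism $V\to\CC^m$, and the holonomy $\rho$ is the action of $\Gamma$ on $V$. The map $f$ sends $x$ to the Euclidean norm $|v|_x^2=\sum_j|v_j(x)|^2$, and $|\rho(\ga)v|_{\ga x}=|v|_x$. By (\ref{flat}),
\[
\partial(v_j\bar w_j)=-a_{j-1}v_{j-1}\bar w_j-\bar a_jv_j\bar w_{j+1}.
\]
The alternating sum over $j$ leaves two terms, both symmetric in $v,w$. So
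\[
\omega(v,w)=\sum_{j=1}^m(-1)^j\,\mathrm{Im}(v_j\bar w_j)
\]
is constant on $\DD$. It is the invariant symplectic form on $V$.

\subsection{Zeros}\label{prezeros}
We use the similarity principle of Bers and Vekua \cite{Vekua} in the following form.

\begin{thm}\label{similar}
Let $F$ be continuous on a domain in $\CC$. Suppose its distributional derivative $\db F$ is a function with $|\db F|\leq b|F|$, where $b\in L^{3/2}\cap L^3$. Then $F=e^s\Phi$, where $\Phi$ is holomorphic, $s$ is continuous, and $\sup|s|\leq C(\|b\|_{3/2}+\|b\|_3)$ for a universal constant $C$.
\end{thm}

Let $v\neq0$ solve (\ref{flat}). Since $a_1,\cdots,a_{m-1}$ never vanish, all components are obtained by differentiation from $v_m$, and also from $v_1$. So neither of these two vanishes on an open set. By (\ref{flat}), Theorem \ref{similar} applies locally to $v_m$ and to $\bar v_1$. Their zeros are therefore isolated, and the order of each zero equals its local degree. By the \emph{zeros of $v$} we mean the zeros of $v_1$ together with those of $v_m$, with multiplicity.

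Because the local degrees are positive, \emph{zeros are stable}. That is, suppose solutions of systems of the form (\ref{flat}) converge locally uniformly to $v$, and $v_1$ (or $v_m$) has a zero of order $k$ at $x$. Then their first (or last) components eventually have $k$ zeros near $x$.

For $0\leq k\leq m$, define
\[
P_k(x)=\{v: v_{k+1}(x)=\cdots=v_m(x)=0\},\qquad Q_k(x)=\{v: v_1(x)=\cdots=v_k(x)=0\}.
\]
They have dimensions $2k$ and $2m-2k$. Differentiating (\ref{flat}), we see that $v\in P_k(x)$ if and only if $v_m$ vanishes at $x$ to order at least $m-k$. Likewise, $v\in Q_k(x)$ if and only if $v_1$ vanishes at $x$ to order at least $k$. This subsection applies to any solution of (\ref{toda}) on a disk.

\subsection{Anosov representations}
Let $\sigma_1\geq\sigma_2\geq\cdots$ denote singular values, and fix $x\in\DD$. By \cite{KLP,BPS}, $\rho$ is $j$-Anosov if and only if there are $a,c>0$ with
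\begin{equation}\label{gap}
\sigma_j(\rho(\ga))\geq c\,e^{a\dist(x,\ga x)}\,\sigma_{j+1}(\rho(\ga))\quad\text{for all }\ga\in\Gamma.
\end{equation}
In that case, as $\ga x\to t\in\partial\DD$, the span of the $j$ longest axes of the image of the unit ball under $\rho(\ga)$ converges to a $j$-plane $\xi^j(t)$. The map $\xi^j$ is continuous and equivariant.

\section{Maximum principle and approximation}\label{MaxP}
The following is a version with boundary of the maximum principle in \cite[Lemma 3.1]{DaiLi}.

\begin{lem}\label{mp}
Let $c_{ij}$ be continuous functions on a bounded domain $B\subset\CC$, with $c_{ij}\geq0$ for $i\neq j$ and $\sum_ic_{ij}\leq0$ for each $j$. Suppose $w_i\in C^2(B)$ satisfy $\triangle w_i+\sum_jc_{ij}w_j\leq0$, and $\liminf w_i\geq0$ at $\partial B$. Then $w_i\geq0$ for all $i$.
\end{lem}
\begin{proof}
Let $w_i^-=\max(-w_i,0)$. Kato's inequality gives $\triangle w_i^-\geq-\sum_jc_{ij}w_j^-$ as distributions. Summing over $i$ shows that $\sum_iw_i^-$ is subharmonic. It tends to zero at $\partial B$, so it vanishes.
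\end{proof}

Put $\kappa_j=\frac12j(m-j)$ and $c_j=\kappa_{j-1}-\kappa_j=j-\frac{m+1}2$. For a disk $B$, let $g_B$ be its Poincar\'e density, normalized by $\triangle\log g_B=g_B$. Define $u^{0,B}$ by
\[
e^{u^{0,B}_{j+1}-u^{0,B}_j}=\kappa_jg_B,\qquad \sum_ju_j^{0,B}=0.
\]
Then $u_j^{0,B}-c_j\log g_B$ is constant, $u^{0,B}_m=-u_1^{0,B}$, and $u^{0,B}$ solves (\ref{toda}) with $\mu=\nu=0$.

From now on, a \emph{ball} is an open hyperbolic ball $B\subset\DD$ of finite radius. Let $\tau_B$ be the harmonic function on $B$ with the boundary values of $\frac1m\sum_ju_j$.

\begin{prop}\label{approx}
On each ball $B$, there is a unique solution $u^B$ of (\ref{toda}), with the given $\mu,\nu$, such that
\begin{equation}\label{decay}
u^B_j-u_j^{0,B}-\tau_B=O(\dist(\cdot,\partial B)),\qquad 1\leq j\leq m.
\end{equation}
Denote its coefficients by $A^B_j$. With a constant $C$ independent of $B$, we have:\\
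(1) $\kappa_jg_B\leq A_j^B\leq Cg_B$ for $1\leq j\leq m-1$, and $A_0^B,A_m^B\leq Cg_0$;\\
(2) $|u^B_j-u_j^{0,B}-\tau_B|\leq C(1+\dist(\cdot,\partial B))$;\\
(3) $|u^B-u|+|d(u^B-u)|_{g_0}$ at $z\in B$ tends to zero as $\dist(z,\partial B)\to\infty$, uniformly in $z$ and $B$.
\end{prop}
\begin{proof}
Step 1: Existence and uniqueness. For $w_j=u_j^B-u_j^{0,B}-\tau_B$, the equation reads $\triangle w_j=G_{j-1}-G_j$, where
\[
G_0=b_0e^{2w_1},\qquad G_j=\kappa_jg_B(e^{w_{j+1}-w_j}-1)\quad(1\leq j\leq m-1),\qquad G_m=b_me^{-2w_m},
\]
and $b_0,b_m\geq0$ are bounded on $B$. This system is cooperative. Write $B=\{|z-z_0|<r\}$ and let $W=b\,(r^2-|z-z_0|^2)$, with a constant $b\geq\sup(b_0+b_m)$. Then $(W,\cdots,W)$ is a supersolution and $(-W,\cdots,-W)$ is a subsolution. On each smaller concentric disk, monotone iteration \cite[Chapter 8]{Pao} gives a solution between them. By interior estimates, a subsequence converges to a solution on $B$ with $|w_j|\leq W$.

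The difference of two solutions satisfies a linear system as in Lemma \ref{mp}, which gives uniqueness. Condition (\ref{decay}) only involves $A_j^B/g_B$ and $\sum_j(u^B_j-u_j)$, which do not depend on frames or coordinates. So the family of functions $u^B-u$ is $\Gamma$-equivariant.

Step 2: Bounds for $A_j^B$, $1\leq j\leq m-1$. Let $x_j=\log(A_j^B/\kappa_jg_B)$, which tends to zero at $\partial B$. Put $p_j=\kappa_jg_B\int_0^1e^{tx_j}dt$ and $p_0=p_m=0$. Since $\triangle\log A_j^B=2A^B_j-A^B_{j-1}-A^B_{j+1}$ and $A^B_0,A_m^B\geq0$,
\[
\triangle x_j+p_{j-1}x_{j-1}-2p_jx_j+p_{j+1}x_{j+1}\leq0.
\]
By Lemma \ref{mp}, $x_j\geq0$. This is the domination argument of \cite[Section 4]{DaiLi}.

For the upper bound we use Simpson's estimate, see \cite[Proposition 2.1]{Mochizuki}. It says that for a harmonic bundle on the unit disk, the norm of the Higgs field at the origin is bounded in terms of the rank and a bound on the eigenvalues. Here the eigenvalues have squared modulus $|\mu\nu|^{1/m}\leq Cg_0\leq Cg_B$. Applying the estimate on unit balls of $g_B$ gives $A_j^B\leq Cg_B$.

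Step 3: A uniform bound. Let $\lambda=\log(g_B/g_0)\geq0$, $d_j=u_j^B-u_j-c_j\lambda$ and $s=\frac1m\sum_jd_j$. By Step 2, $|d_j-s|\leq C_0$. The function $s$ tends to zero at $\partial B$, and
\begin{equation}\label{trace}
m\triangle s=(A_0^B-A_0)-(A_m^B-A_m),\quad A_0^B=A_0e^{2d_1-(m-1)\lambda},\quad A_m^B=A_me^{-2d_m-(m-1)\lambda}.
\end{equation}
Choose the coordinate on $\DD$ so that $B=\{|z|<r\}$, and let $\beta=(1-r^2)/(1-|z|^2)$. On $B$,
\[
0<\beta<1,\qquad\triangle\beta\geq\tfrac12\beta g_0,\qquad e^{\lambda/2}=\frac r{1-\beta}.
\]
Consider the relatively compact open set $\{s>C_0+m\}\subset B$. There $A_m^B\leq A_m$. If moreover $\beta\leq\frac12$, then $\lambda<2$ and $A_0^B\geq A_0$. So $\triangle s\geq-C\beta g_0$ on this set, and $s+2C\beta$ is subharmonic on it. Hence $s\leq C_0+m+2C$. The lower bound is symmetric. So the $d_j$ are uniformly bounded, and (\ref{trace}) completes the proof of (1).

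The function $\frac1m\sum_ju_j-\tau_B$ vanishes on $\partial B$, and its Laplacian is bounded by $Cg_0$. Since $\triangle\log\beta=\frac12g_0$, its modulus is at most $-2C\log\beta\leq2C\dist(\cdot,\partial B)$. With the bounds on $s$ and $x_j$, this gives (2).

Step 4: Convergence. Suppose (3) fails at points $z_i\in B_i$. Using $\Gamma$, we may keep $z_i$ in a compact set. Then the $B_i$ exhaust $\DD$ and $\lambda\to0$ locally. By Step 3, a subsequence of $u^{B_i}-u$ converges smoothly on compact sets to a bounded $w\not\equiv0$ with
\[
\triangle w_j=A_{j-1}(e^{y_{j-1}}-1)-A_j(e^{y_j}-1),\qquad y_0=2w_1,\quad y_j=w_{j+1}-w_j,\quad y_m=-2w_m.
\]
This equation is $\Gamma$-invariant. Passing to a limit of translates, we may assume that $|w|^2$ attains a positive maximum. With $\ep_0=\ep_m=\frac12$ and $\ep_j=1$ otherwise,
\[
\tfrac12\triangle|w|^2=\sum_{j=1}^m|\partial w_j|^2+\sum_{j=0}^m\ep_jA_jy_j(e^{y_j}-1).
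\]
All terms on the right are nonnegative, so they all vanish by the strong maximum principle. Hence the $w_j$ equal one constant. Since $A_0$ or $A_m$ is not identically zero, this constant is zero, a contradiction.
\end{proof}

Let $V^B$ be the space of solutions of (\ref{flat}) on $B$ formed with $u^B$. By (3), the parallel transport of $V^B$ along a geodesic segment of bounded length is as close as we wish to that of $V$, once the segment is far enough from $\partial B$.

\section{Zeros of flat sections}\label{zeros}
In this section, we show that the elements of $V^B$ have exactly $m-1$ zeros, if zeros on $\partial B$ are included.

Take a M\"obius coordinate $\zeta$ identifying $B$ with the unit disk, and transform the frames of the $L_j$ accordingly. Multiply all these frames by one holomorphic function so that $\tau_B$ becomes zero. We call this a \emph{normal gauge}. In it $\mu,\nu$ are bounded and $u^B-u^{0,B}=O(1-|\zeta|)$. For $v\in V^B$, put
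\[
\psi=e^{-u^B_m/2}v_m,\qquad\chi=e^{u_1^B/2}v_1,\qquad
\Psi_v(\zeta)=\begin{cases}\psi(\zeta),&|\zeta|<1,\\(-\zeta)^{m-1}\chi(1/\bar\zeta),&|\zeta|>1.\end{cases}
\]

\begin{prop}\label{count}
$\Psi_v$ extends to a continuous section of $\mathcal O(m-1)$ on the Riemann sphere. As a distribution it satisfies $|\db\Psi_v|\leq b|\Psi_v|$, where
\begin{equation}\label{vekua}
b(\zeta)=A_m^B(\zeta)^{\frac12}\ \text{ for }|\zeta|<1,\qquad b(\zeta)=|\zeta|^{-2}A_0^B(1/\bar\zeta)^{\frac12}\ \text{ for }|\zeta|>1.
\end{equation}
For $v\neq0$, it has exactly $m-1$ zeros with multiplicity, and they depend continuously on $v$.
\end{prop}
\begin{proof}
Here constants may depend on $B$. Write $\zeta=\tanh(t/2)e^{i\theta}$ and $w=u^B-u^{0,B}$. Both $w$ and $g_B^{-1}\triangle w$ are $O(e^{-t})$. By interior estimates on unit balls of $g_B$, so is $|dw|_{g_B}$. Put $y_j=(-e^{-i\theta})^jv_j$. Since $u^{0,B}$ is radial, (\ref{flat}) gives
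\[
\frac{\partial y}{\partial t}=(J+R)y,\qquad\|R\|\leq Ce^{-t}.
\]
Here $R$ is real-linear, and $J$ is the symmetric tridiagonal matrix with zero diagonal and $J_{j,j+1}=\frac12\sqrt{j(m-j)}$. The largest eigenvalue of $J$ is $\frac{m-1}2$. It is simple, with eigenvector $e$ given by $e_j=\binom{m-1}{j-1}^{1/2}$.

By Gronwall's inequality, $e^{-(m-1)t/2}y$ is bounded. By variation of constants, it converges to $\ell(\theta)e$ uniformly in $\theta$, for a continuous complex function $\ell$. The functions $e^{(m-1)t/2}e^{-u^B_m/2}$ and $e^{(m-1)t/2}e^{u^B_1/2}$ converge uniformly to the same positive constant, and $e_1=e_m$. So $\psi,\chi$ extend continuously to the unit circle, where $\psi=(-\zeta)^{m-1}\chi$. This proves the first claim.

By (\ref{flat}), $\db\psi=-a_m^B\bar\psi$ and $\partial\chi=-a_0^B\bar\chi$. This gives the differential inequality off the circle. As $\Psi_v$ is continuous, the circle does not contribute to $\db\Psi_v$. The function $b$ is bounded and $O(|\zeta|^{-2})$. So Theorem \ref{similar} applies on $\CC$, and $\Psi_v=e^s\Phi$ with $s$ bounded. The entire function $\Phi$ is $O(|\zeta|^{m-1})$, hence is a nonzero polynomial of degree at most $m-1$. Including infinity, $\Psi_v$ has $m-1$ zeros, of positive local degree. They vary continuously because $\Psi_v$ is linear in $v$.
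\end{proof}

Fold the sphere onto $\bar B$ by the reflection $\zeta\mapsto1/\bar\zeta$. The zeros of $\Psi_v$ become $m-1$ points of $\bar B$, which we call the zeros of $v\in V^B$. Inside $B$, they agree with the zeros defined in Section \ref{prezeros}.

\begin{thm}\label{Zeros}
Every nonzero $v\in V$ has at most $m-1$ zeros in $\DD$.
\end{thm}
\begin{proof}
Let $v^B\in V^B$ have the same value as $v$ at the origin. As $B$ exhausts $\DD$, $v^B\to v$ locally uniformly. Since zeros are stable, the claim follows from Proposition \ref{count}.
\end{proof}

This proves Theorem \ref{IntroZeros}. We record two consequences.

\begin{cor}\label{transverse}
(1) Every $2k$-plane in the closure of $\{P_k(y):y\in\DD\}$ is transverse to $Q_k(x)$, for every $x\in\DD$.\\
(2) The representation $\rho$ is discrete and faithful, and $f$ is proper.
\end{cor}
\begin{proof}
(1) Suppose $0\neq v\in Q_k(x)$ is a limit of $v^i\in P_k(y_i)$. For large $i$, the first component of $v^i$ has at least $k$ zeros near $x$, and the last has at least $m-k$ zeros at $y_i$. This contradicts Theorem \ref{Zeros}.

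(2) Suppose $\rho(\ga_i)\to T\in Sp(V)$ for distinct $\ga_i$. Choose $v\neq0$ such that $Tv$ has a zero at a point $x$. Then $\rho(\ga_i)v$ has a zero near $x$, so $v$ has a zero near $\ga_i^{-1}x$ for all large $i$. This is impossible. So $\rho$ is a proper map. The claim follows since $\Gamma$ is torsion-free and cocompact.
\end{proof}

\section{Embeddedness of the minimal surfaces}\label{embed}
Let $M(x,y)$ be the parallel transport, that is, the real-linear map of $\CC^m$ with $v(x)=M(x,y)v(y)$ for $v\in V$. Let $\delta_k(x,y)$ be the determinant of its upper left $2k\times2k$ real block. It does not depend on the frames. By Corollary \ref{transverse}, $\delta_k$ never vanishes. It equals $1$ on the diagonal, so it is positive. Also $\delta_0=\delta_m=1$. Since $M$ preserves the block diagonal form $\omega$, we have $\delta_k(x,y)=\delta_k(y,x)$.

The next lemma couples $\delta_k$ to its two neighbours.

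\begin{lem}\label{levi}
Let $1\leq k\leq m-1$ and $F=\log\delta_k$. Then
\[
F_{x\bar x}\leq A_k(x),\qquad F_{y\bar y}\leq A_k(y),\qquad|F_{\bar xy}|^2\geq A_k(x)A_k(y)\frac{\delta_{k-1}\delta_{k+1}}{\delta_k^2}.
\]
\end{lem}
\begin{proof}
View the $v_j(x)$ as complex covectors on $V$, and let $\Omega_k(x)=\bigwedge_{j\leq k}\frac i2v_j\wedge\bar v_j$. Then $\delta_k(x,y)$ is the value of $\Omega_k(x)$ on the oriented $2k$-vector $p_k(y)$ which spans $P_k(y)$ and has norm one at $y$. From (\ref{flat}),
\[
\partial\Omega_k=-a_k\,\Omega_{k-1}\wedge\tfrac i2v_k\wedge\bar v_{k+1},\qquad
\triangle\Omega_k=A_k\big(\Omega_k+\Omega_{k-1}\wedge\tfrac i2v_{k+1}\wedge\bar v_{k+1}\big).
\]
The covector $v_k(x)$ maps the $2$-plane $P_k(y)\cap Q_{k-1}(x)$ isomorphically to $\CC$. On this plane, write $v_{k+1}=\alpha v_k+\beta\bar v_k$. Then $F_x=-a_k\bar\alpha$ and $(\delta_k)_{x\bar x}/\delta_k=A_k(1+|\alpha|^2-|\beta|^2)$. So $F_{x\bar x}=A_k(1-|\beta|^2)$. This gives the first inequality, and the second follows by symmetry.

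Write (\ref{flat}) as $dv=-\mathcal Av$. In $2\times2$ real blocks, $\mathcal A$ is tridiagonal with traceless diagonal blocks. Its $(j+1,j)$ and $(j,j+1)$ blocks are multiplication by $a_jdz$ and $a_jd\bar z$. Now split $M$ and $\mathcal A$ according to $\CC^m=\CC^k\oplus\CC^{m-k}$, and let $S=M_{22}-M_{21}M_{11}^{-1}M_{12}$. From $d_xM=-\mathcal A(x)M$ and $d_yM=M\mathcal A(y)$, we get
\[
d_xF=-\tr\big(\mathcal A_{12}(x)M_{21}M_{11}^{-1}\big),\qquad d_y(M_{21}M_{11}^{-1})=S\mathcal A_{21}(y)M_{11}^{-1}.
\]
Let $S'$ be the first diagonal $2\times2$ block of $S$, and $T'$ the last one of $M_{11}^{-1}$. Write $S'z=sz+s'\bar z$ and $T'z=tz+t'\bar z$. The mixed second derivative of $F$ in directions $X,Y\in\CC$ is
\[
-a_k(x)a_k(y)\tr_{\R}(\bar XS'YT')=-2a_k(x)a_k(y)\,\mathrm{Re}\big(st\bar XY+s'\bar t'\bar X\bar Y\big).
\]
So $F_{\bar xy}=-a_k(x)a_k(y)st$. By the determinant identities of Schur and Jacobi,
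\[
|s|^2\geq\det S'=\frac{\delta_{k+1}}{\delta_k}>0,\qquad|t|^2\geq\det T'=\frac{\delta_{k-1}}{\delta_k}>0.
\]
The third inequality follows.
\end{proof}

\begin{prop}\label{twopoint}
We have $\delta_k(x,y)\geq1$ for all $k$ and all $x,y\in\DD$.
\end{prop}
\begin{proof}
By Corollary \ref{transverse} and cocompactness, the angle at $x$ between $P_k(y)$ and $Q_k(x)$ is bounded below. So $\delta_k(x,y)\geq c|p_k(y)|_x$. Since $\omega^k(p_k(y))$ is a nonzero constant and $|\omega^k|_x$ is constant, $|p_k(y)|_x$ is bounded below. Hence $b_k=\inf\log\delta_k$ is finite.

Let $1\leq k\leq m-1$. The product $\DD\times\DD$ is complete with bounded curvature. By Omori's theorem \cite{Omori}, there are points where $\log\delta_k\to b_k$ and the Hessian of $\log\delta_k$ is at least $-o(1)$. At these points, Lemma \ref{levi} gives
\[
A_k(x)A_k(y)\frac{\delta_{k-1}\delta_{k+1}}{\delta_k^2}\leq\big(A_k(x)+o(1)g_0(x)\big)\big(A_k(y)+o(1)g_0(y)\big).
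\]
As $A_k/g_0$ is bounded below, we obtain $b_{k-1}+b_{k+1}\leq2b_k$. A concave sequence with $b_0=b_m=0$ is nonnegative.
\end{proof}

\begin{thm}\label{Embed}
The map $f$ is a proper embedding.
\end{thm}
\begin{proof}
Since $\tr\phi^2=0$ and $\phi$ never vanishes, $f$ is a conformal immersion. It is proper by Corollary \ref{transverse}. Suppose $f(x)=f(y)$, so that $M(x,y)$ is orthogonal. Its upper left $2\times2$ block has norm at most $1$, and determinant at least $1$ by Proposition \ref{twopoint}. So this block is orthogonal, and $P_1(x)=P_1(y)$. If $x\neq y$, a nonzero vector in this plane has $2(m-1)$ zeros, which contradicts Theorem \ref{Zeros}.
\end{proof}

This proves Theorem \ref{IntroEmbed}.

\begin{proof}[Proof of Theorem \ref{IntroHitchin}]
For $q_n=0$ the map is a totally geodesic embedding. For even $n$, apply Theorem \ref{Embed} with $m=\frac n2$, $\mu=1$ and $\nu=q_n$.

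Let $n$ be odd and $q_n\neq0$. Take $m=n$, $N=\mathcal O$ and $\mu=\nu=q_n$. The harmonic metric $\mathrm{diag}(e^{u_1},\cdots,e^{u_n})$ of the rank $n$ bundle has $u_{n+1-j}=-u_j$, so it solves (\ref{toda}). Therefore Theorem \ref{Embed} applies to the resulting bundle of rank $2n$.

The system (\ref{flat}) is now preserved by the involution $(v_j)\mapsto(\bar v_{n+1-j})$. Let $V_\pm$ be its eigenspaces. On $V_+$ we have $v_0=v_n$ and $v_{n+1}=v_1$, so $V_+$ is the space of real flat sections of the rank $n$ bundle. The involution preserves each norm $|\cdot|_x$, and it changes the sign of $\omega$ because $n$ is odd. So $V_+$ and $V_-$ are orthogonal Lagrangians, and $\omega$ identifies $V_-$ isometrically with $V_+^*$. Thus $f(x)$ is a continuous function of the restriction of $|\cdot|_x$ to $V_+$. This restriction is the minimal immersion in the statement, which is therefore injective and proper.
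\end{proof}

\section{The Anosov property}\label{anosov}
In this section $(E,\phi)$ is stable, so $\rho$ is irreducible. The main point is that a small change of $v\in V^B$ cannot move a zero across a strip, uniformly in $B$. For this we build a path across $B$ on which no vector near $v$ has a zero. The first lemma handles the part of the path far from $\partial B$, and the second handles its ends.

\begin{lem}\label{proximal}
Let $0\neq v\in V$ and let $I\subset\partial\DD$ be an open arc. There are $\ga\in\Gamma\setminus\{1\}$ with repelling point $\ga^-\in I$ and a $\rho(\ga)$-invariant splitting $V=E^+\oplus E^-$ such that:\\
(1) $\rho(\ga)$ is a similarity of $E^+$ for some inner product, with ratio larger than its spectral radius on $E^-$;\\
(2) the nonzero vectors of $E^+$ have no zeros;\\
(3) $v\notin E^-$;\\
(4) for some $x\in\DD$, the plane $P_1(x)$ contains a complement of $E^-$.
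\end{lem}
\begin{proof}
Part (1) is the usual construction from the proximal dimension, see \cite{AMS}. Let $p$ be the least rank of a nonzero element in the closure of the semigroup $\R\rho(\Gamma)$, and let $\pi$ be such an element. By irreducibility, we may multiply $\pi$ by an element of $\rho(\Gamma)$ so that $\pi^2\neq0$. Then $\pi^2$ has rank $p$, so $V=\mathrm{im}\,\pi\oplus\ker\pi$. Choose $\ga$ such that a multiple of $\rho(\ga)$ is close to $\pi$. It has an invariant splitting with $\dim E^+=p$, whose eigenvalues on $E^+$ are larger in modulus than those on $E^-$. (If $p=2m$, take any $\ga\neq1$ and $E^-=0$.) By minimality of $p$, every limit of normalized positive powers of $\rho(\ga)$ is invertible on $E^+$. So these powers are relatively compact in $PGL(E^+)$, which gives (1).

Suppose $0\neq w\in E^+$ has a zero. By (1), multiples of $\rho(\ga)^iw$ converge to $w$ along a sequence $i\to\infty$. Their zeros are the $\ga^i$-translates of a finite set, so they leave every compact set. This contradicts the stability of zeros and proves (2). In particular $w\mapsto w_1(x)\in\CC$ is injective on $E^+$, so $p\leq2$.

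For an open arc $I$ which is not dense, let $S_I$ be the intersection of the spaces $\rho(\eta)E^-$ over all $\eta\in\Gamma$ with $\eta\ga^-\in I$. Then $S_{\eta I}=\rho(\eta)S_I$, and $S_I$ decreases as $I$ grows. Any such arc can be moved into any other by $\Gamma$, so all $S_I$ have the same dimension. Hence nested arcs give the same space, and $S_I$ is independent of $I$. It is a proper invariant subspace, so it is zero. Replacing $\ga$ by a conjugate, we obtain $\ga^-\in I$ and (3).

The covector $\omega(w,\cdot)$ vanishes on $P_1(x)$ exactly when $w_1(x)=0$. So for (4) we need $x$ such that $w\mapsto w_1(x)$ is injective on the $\omega$-orthogonal of $E^-$, which has dimension $p$. This is clear if $p=1$. If $p=2$, let $w,w'$ be a basis and suppose there is no such $x$. Then $w'_1=\theta w_1$ on a small disk, for a real function $\theta$. By (\ref{flat}), $\partial\theta=0$, so $\theta$ is constant. Then $w'=\theta w$, a contradiction.
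\end{proof}

\begin{lem}\label{boundary}
For each $L\geq1$ there is $\eta>0$ with the following property. Let $B$ be a ball, $y\in B$ with $1\leq\dist(y,\partial B)\leq L$, and $\ell$ a shortest closed segment from $y$ to $\partial B$. Suppose $0\neq p\in V^B$ has no zero within distance $L+1$ of $y$. Then no $w\in V^B$ with $|w-p|_y\leq\eta|p|_y$ has a zero on $\ell$.
\end{lem}
\begin{proof}
Constants below may depend on $L$, but not on $B$ or $y$. Center the coordinate $z$ of $\DD$ at $y$, and take a normal gauge with $\zeta(y)=0$ and $\zeta(\ell)=[0,1]$. The M\"obius map $z\mapsto\zeta$ fixes $0$, has derivative of modulus at least $1$ there, and sends the ball of radius $1$ into the unit disk. Such maps form a compact family. So there is a fixed thin neighbourhood $W$ of $[0,\infty]$ in the $\zeta$-sphere, whose fold lies within distance $L+1$ of $y$. On this fold, the density of $g_0$ in the coordinate $\zeta$ is bounded.

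Regard $W$ as a bounded plane domain through a fixed M\"obius map, and trivialize $\mathcal O(m-1)$ near $\bar W$. By Proposition \ref{approx}(1) and (\ref{vekua}), $|\db\Psi_w|\leq C|\Psi_w|$ on $W$ for all $w\in V^B$. So $\Psi_w=e^s\Phi_w$ on $W$, with $\Phi_w$ holomorphic and $|s|\leq C$.

By Proposition \ref{approx}(1), the function $\log|w|_\zeta$ is uniformly Lipschitz for $g_B$. Together with Proposition \ref{approx}(2), this gives $|\Psi_w|\leq Cd^{-C}|w|_y$ on $W$, where $d$ is the spherical distance to the unit circle. Since $\log d$ is integrable, the sub-mean value inequality for $\log|\Phi_w|$ gives
\begin{equation}\label{upper}
|\Psi_w|\leq C|w|_y
\end{equation}
on a smaller connected neighbourhood $W'$ of $[0,\infty]$.

Fix a small closed disk $U\subset W'$ around $\zeta=0$. By Proposition \ref{approx}(1), (2) and elliptic estimates, the triples $(u^B,\mu,\nu)$ form a precompact family in $C^\infty$ near $U$. For each limit triple, a nonzero solution of (\ref{flat}) has $v_m\not\equiv0$ on $U$. Hence $\sup_U|\Psi_p|\geq c|p|_y$. As $\Phi_p$ has no zeros in $W$, the function $\log(|\Phi_p|/|p|_y)$ is harmonic. It is bounded above on $W'$ by (\ref{upper}). Harnack's inequality gives $|\Psi_p|\geq c'|p|_y$ on $[0,\infty]$. We conclude by applying (\ref{upper}) to $w-p$.
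\end{proof}

For a unit speed geodesic $c$ in $\DD$, let $H_t$ be the closed half-plane containing $c([t,\infty))$ and bounded by the perpendicular to $c$ at $c(t)$.

\begin{prop}\label{strip}
There are $\ep\in(0,1)$ and $L_0>0$ with the following property. Let $c$ be a geodesic and $B$ a ball containing the ball of radius $L_0$ around $c(0)$. Let $v,v'\in V^B$, with $v\neq0$ and $|v'-v|_{c(0)}\leq\ep|v|_{c(0)}$. Then $v'$ has at least as many zeros in $H_0$ as $v$ has in $H_1$.
\end{prop}
\begin{proof}
Suppose there are counterexamples $(c^n,B_n,v^n,v'^n)$ with $\ep\to0$ and $L_0\to\infty$. Using $\Gamma$, we may assume that $c^n\to c$. Then the $B_n$ exhaust $\DD$. After scaling and passing to a subsequence, $v^n$ and $v'^n$ converge locally uniformly to the same nonzero $v\in V$. Let $S$ be the open strip between the perpendiculars to $c$ at $c(\frac13)$ and $c(\frac23)$. Its two ends are open arcs $I,I'\subset\partial\DD$. Call a subset of $\bar B_n$ \emph{free} if it contains no zero of any vector in the segment $[v^n,v'^n]$.

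Step 1: A free path towards $I$. Apply Lemma \ref{proximal} to $v$ and $I$, and let $\Pi\subset P_1(x)$ be a complement of $E^-$. Let $\Pi_n\subset V^{B_n}$ be the subspace with the same values at $x$. By Proposition \ref{count}, all zeros of a nonzero vector in $\Pi_n$ lie at $x$.

Take $y_0$ on the axis of $\ga$, and put $y_i=\ga^{-i}y_0$. Identify the fiber of the real bundle at $y_i$ with the fiber at $y_0$ by $\ga^i$, and the latter with $V$. Then the parallel transport of $V$ from $y_i$ to $y_{i+1}$ is $T=\rho(\ga)$. Denote the corresponding transport of $V^{B_n}$ by $T_{n,i}$. Choose Euclidean norms on $E^\pm$ such that a multiple of $T$ is an isometry on $E^+$ and a strict contraction on $E^-$. Let
\[
\mathcal C=\{w^++w^-:\ w^\pm\in E^\pm,\ |w^-|\leq a|w^+|\}.
\]
By Lemma \ref{proximal}(2), we can fix $a>0$ so small that nonzero vectors of $\mathcal C$ have no zeros on $[y_0,y_1]$. By Proposition \ref{approx}(3), there is $L_1\geq1$ such that the following hold whenever $[y_i,y_{i+1}]$ lies in $B_n$ at distance at least $L_1$ from $\partial B_n$:\\
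(a) a nonzero element of $V^{B_n}$ whose value at $y_i$ is in $\mathcal C$ has no zeros on $[y_i,y_{i+1}]$;\\
(b) $T_{n,i}$ preserves $\mathcal C$, and acts as a uniform contraction on the set of graphs of linear maps $E^+\to E^-$ of norm at most $a$.

Fix $i_0$ such that the axis beyond $y_{i_0}$ lies in $S$, and such that $T^{i_0}v$ and $T^{i_0}\Pi\setminus\{0\}$ lie in the interior of $\mathcal C$. For large $n$, the values at $y_{i_0}$ of $\Pi_n$ and of $[v^n,v'^n]$ lie in $\mathcal C$. Let $i_n\geq i_0$ be the first index for which $[y_{i_n},y_{i_n+1}]$ comes closer than $L_1$ to $\partial B_n$. Then $i_n\to\infty$, and
\[
1\leq\dist(y_{i_n},\partial B_n)\leq L_1+\dist(y_0,y_1).
\]
By (a) and (b), $[y_{i_0},y_{i_n}]$ is free. Every vector of $\mathcal C$ lies on a graph as in (b). So the angle at $y_{i_n}$ between $w$ and $\Pi_n$ tends to zero, uniformly for $w\in[v^n,v'^n]$. Since $\dist(x,y_{i_n})\to\infty$, Lemma \ref{boundary} shows that a shortest segment from $y_{i_n}$ to $\partial B_n$ is free for large $n$. It has bounded length, so it converges to $\ga^-$ and eventually lies in $S$.

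Step 2: Separation. Do the same for $I'$. Join the two starting points by a fixed compact path in $S$ avoiding the finitely many zeros of $v$. For large $n$, we obtain a free path in $S\cap\bar B_n$, whose endpoints lie on $\partial B_n$ and converge to points of $I$ and $I'$. Let $H_t^n$ be the half-planes of $c^n$. The path separates $\bar B_n\cap H_1^n$ from $\bar B_n\setminus H^n_0$. Along $[v^n,v'^n]$ the zeros move continuously and never meet the path. So $v'^n$ has at least as many zeros in $H_0^n$ as $v^n$ has in $H_1^n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroAnosov}]
Fix $1\leq k\leq m-1$, a geodesic $c$ and an integer $l\geq1$. Let $B$ be a ball such that $c([-1,l+1])$ lies in $B$ at distance at least $L_0+1$ from $\partial B$. We work in $V^B$ and write $|\cdot|_i$ for $|\cdot|_{c(i)}$. The constants below do not depend on $c$, $l$ or $B$. By Proposition \ref{approx}(1), consecutive norms are uniformly comparable.

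For $0\leq i\leq l+1$, define the nested cones
\[
\mathcal K_i=\{0\}\cup\{v\in V^B:\ v\text{ has at least }m-k\text{ zeros in }H_i\}.
\]
They all contain the $2k$-plane $P=P_k(c(l+1))$. By Proposition \ref{count}, they meet $Q=Q_k(c(-1))$ only at zero. Let $\mathcal S_i$ be the set of $2k$-planes contained in $\mathcal K_i$. It is a nonempty subset of the affine space of complements of $Q$, whose vector space is $\Hom(V^B/Q,Q)$. Let $\|\cdot\|_i$ denote the operator norm on this space induced by $|\cdot|_i$, and also its dual norm.

Proposition \ref{strip} has two consequences for $1\leq i\leq l$. First, a vector close to a nonzero vector of $\mathcal K_i$ lies in $\mathcal K_{i-1}$, hence not in $Q$. So the angle at $c(i)$ between $\mathcal K_i$ and $Q$ is bounded below, and $\mathcal S_i$ has diameter at most $C$ for $\|\cdot\|_i$. We take $C>2\ep$. Second, if $\Pi\in\mathcal S_{i+1}$ and $\|Z\|_i\leq\ep$, then $\Pi+Z\in\mathcal S_i$.

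For a linear functional $\Lambda$ on $\Hom(V^B/Q,Q)$, let $o_i$ be its oscillation on $\mathcal S_i$. The two facts give
\[
o_{i+1}+2\ep\|\Lambda\|_i\leq o_i\leq C\|\Lambda\|_i.
\]
So $o_{i+1}\leq(1-2\ep/C)o_i$, and hence $\|\Lambda\|_l\leq C'e^{-al}\|\Lambda\|_1$ for some $a>0$.

Take $\Lambda(Z)=\lambda(Z[v])$ with $v\in P$ and $\lambda\in Q^*$. Its norm is $|\lambda|_i\,|[v]|_i$. By the angle bound, the quotient norm $|[v]|_i$ is comparable to $|v|_i$. Optimizing over $v$ and $\lambda$, we get
\begin{equation}\label{dominate}
\max_{0\neq v\in P}\frac{|v|_{l+1}}{|v|_1}\leq C''e^{-al}\min_{0\neq w\in Q}\frac{|w|_{l+1}}{|w|_1}.
\end{equation}
Letting $B$ exhaust $\DD$, we obtain the same inequality in $V$.

Put $j=\dim Q=2m-2k$, and consider the singular values of the identity map from $(V,|\cdot|_1)$ to $(V,|\cdot|_{l+1})$. By the min-max principle, the maximum in (\ref{dominate}) is at least $\sigma_{j+1}$ and the minimum is at most $\sigma_j$. Given $x$ and $\ga$ with $\dist(x,\ga x)\geq1$, choose $c$ and $l$ with $c(l+1)=\ga^{-1}x$ and $\dist(c(1),x)\leq1$. Since $|v|_{\ga^{-1}x}=|\rho(\ga)v|_x$, we obtain (\ref{gap}).
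\end{proof}

\begin{proof}[Proof of Corollary \ref{IntroToledo}]
Conjugating by an antisymplectic map changes the sign of the Toledo invariant, so let $d>0$. Choose an effective divisor $D$ of degree $2m(g-1)-2d$ and a line bundle $N$ with $N^2=K^m(-D)$. Let $\mu$ be a section with divisor $D$, and let $\nu=0$. The $\phi$-invariant subbundles are the final segments of the chain (\ref{bundle}). The proper ones have negative degree, since
\[
\deg(L_1\oplus\cdots\oplus L_k)=kd+k(m-k)(g-1)>0,\qquad1\leq k\leq m.
\]
So $(E,\phi)$ is stable. The same holds for any $\nu$, because stability is open and scaling $\nu$ is gauge equivalent to scaling $\phi$.

The Toledo invariant is the total degree of every second summand in (\ref{bundle}), that is, $\sum_j(-1)^{j-1}\deg L_j$. This equals $d$ for odd $m$, and $m(g-1)$ for even $m$. Now apply Theorem \ref{IntroAnosov}.
\end{proof}

Finally, we show that odd indices cannot be added to Theorem \ref{IntroAnosov}.

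\begin{prop}\label{odd}
If $\rho$ is $(2k-1)$-Anosov for some $1\leq k\leq m$, then $g-1$ divides $\deg N$.
\end{prop}
\begin{proof}
Let $1\leq i\leq m-1$. By (\ref{dominate}), the plane $P_i(\ga x)$ is exponentially close to the $2i$-plane most contracted by $\rho(\ga)^{-1}$. So $P_i(\ga x)\to\xi^{2i}(t)$ as $\ga x\to t$. By Corollary \ref{transverse}, $\xi^{2i}(t)$ is transverse to every $Q_i(y)$. Put $\xi^0=0$ and $\xi^{2m}=V$. Then evaluation of $v_k$ gives equivariant isomorphisms
\[
\xi^{2k}(t)/\xi^{2k-2}(t)\cong\xi^{2k}(t)\cap Q_{k-1}(y)\cong(L_k)_y.
\]
Thus $\xi^{2k-1}$ defines a real line subbundle in the pullback of $L_k$ to $(\DD\times\partial\DD)/\Gamma=T^1\Sigma$. So the pullback of $L_k^2$ is trivial. By the Gysin sequence, $2g-2$ divides $2\deg L_k=2\deg N+(m+1-2k)(2g-2)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMS} H. Abels, G. Margulis and G. Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995).
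\bibitem{Baraglia} D. Baraglia, \emph{Cyclic Higgs bundles and the affine Toda equations}, Geom. Dedicata 174 (2015).
\bibitem{BG} J. Bochi and N. Gourmelon, \emph{Some characterizations of domination}, Math. Z. 263 (2009).
\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).
\bibitem{Brendle} S. Brendle, \emph{Two-point functions and their applications in geometry}, Bull. Amer. Math. Soc. 51 (2014).
\bibitem{BD} S. Bronstein and C. Davalo, \emph{Anosov deformations of Barbot representations}, preprint, 2025.
\bibitem{BDL} S. Bronstein, C. Davalo and Q. Li, \emph{Anosov representations from cyclic Higgs bundles}, arXiv:2611.14302.
\bibitem{BILW} M. Burger, A. Iozzi, F. Labourie and A. Wienhard, \emph{Maximal representations of surface groups: symplectic Anosov structures}, Pure Appl. Math. Q. 1 (2005).
\bibitem{CTT} B. Collier, N. Tholozan and J. Toulisse, \emph{The geometry of maximal representations of surface groups into $SO_0(2,n)$}, Duke Math. J. 168 (2019).
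\bibitem{DaiLi} S. Dai and Q. Li, \emph{On cyclic Higgs bundles}, Math. Ann. 376 (2020). Numbering refers to the arXiv version of October 2017.
\bibitem{Filip} S. Filip, \emph{Uniformization of some weight 3 variations of Hodge structure, Anosov representations, and Lyapunov exponents}, arXiv:2110.07533.
\bibitem{FO} G. Fusco and W. M. Oliva, \emph{A Perron theorem for the existence of invariant subspaces}, Ann. Mat. Pura Appl. 160 (1991).
\bibitem{Gothen} P. Gothen, \emph{Components of spaces of representations and stable triples}, Topology 40 (2001).
\bibitem{GLW} O. Guichard, F. Labourie and A. Wienhard, \emph{Positivity and representations of surface groups}, arXiv:2106.14584.
\bibitem{Hitchin87} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).
\bibitem{Hitchin92} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).
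\bibitem{HLS} H. Hofer, V. Lizan and J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. 7 (1997).
\bibitem{KLP} M. Kapovich, B. Leeb and J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings}, Geom. Topol. 22 (2018).
\bibitem{Labourie} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).
\bibitem{LM} Q. Li and T. Mochizuki, \emph{Complete solutions of Toda equations and cyclic Higgs bundles over non-compact surfaces}, arXiv:2010.05401.
\bibitem{LZ} Q. Li and J. Zhang, \emph{Non-maximal quasi-isometric $\mathrm{PU}_{2,n+1}$-representations via alternating surfaces in complex pseudo-hyperbolic spaces}, arXiv:2609.24672.
\bibitem{Mochizuki} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016).
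\bibitem{Omori} H. Omori, \emph{Isometric immersions of Riemannian manifolds}, J. Math. Soc. Japan 19 (1967).
\bibitem{Pao} C. V. Pao, \emph{Nonlinear parabolic and elliptic equations}, Plenum Press, 1992.
\bibitem{Simpson88} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).
\bibitem{Vekua} I. N. Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.
\bibitem{Zhang} J. Zhang, \emph{Non-maximal Anosov representations from surface groups to $SO_0(2,3)$}, preprint, 2024.
\end{thebibliography}

\end{document}
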